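\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\Enc}{Enc}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}

\title{From Queries to Samples with the Container Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cost of replacing the queries of a property tester by random
samples, up to a constant factor in the exponent saved. For fixed $q$ and
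$\epsilon$, every property of strings of length $n$ that has a $q$-query
$\epsilon$-tester can be $2\epsilon$-tested from $O(n^{1-1/(3q)}\log n)$ random
coordinates. The original tester may be adaptive and have two-sided error, and the
alphabet may have polynomial size. This improves the bound
$n^{1-1/O(q^2\log^2 q)}$ of Dall'Agnol, Gur, and Lachish and closes the gap to their
lower bound of $n^{1-O(1/q)}$. It also implies that every $q$-query relaxed locally
decodable code for $k$ bits has length $k^{1+\Omega(1/q)}$, which matches the known
constructions. We then show that every $q$-query \emph{quantum} tester can be
replaced by a classical tester that sees $n^{1-\Omega(1/q^4)}$ random coordinates,
and that $n^{1-O(1/q^2)}$ are sometimes needed. Both simulations come from container
lemmas in which larger fingerprints give better containers, following an idea that
Blais and Seth used to test dense graphs.
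\end{abstract}

\section{Introduction}

How much does a property tester lose if it cannot choose where to look? A tester that
receives only random coordinates of its input can run on data that were collected in
advance, and one sample can serve many such testers at once. The study of this model
goes back to Goldreich, Goldwasser, and Ron~\cite{GGR98}. The question can be made
precise as follows.

Let $\Sigma$ be a finite alphabet with $|\Sigma|\ge2$. A string in $\Sigma^n$ is
\emph{$\epsilon$-far} from a property $\Pi\subseteq\Sigma^n$ if it differs from
every member of $\Pi$ in at least $\epsilon n$ coordinates. An
\emph{$\epsilon$-tester} accepts members of $\Pi$ with probability at least $2/3$
and accepts $\epsilon$-far strings with probability at most $1/3$. A
\emph{$p$-sample} is a random set $S\subseteq[n]$ that contains each coordinate
independently with probability $p$. A \emph{sample-based} algorithm with
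\emph{rate} $p$ sees only a $p$-sample $S$ and the values of the input on $S$. Its
\emph{cost} is $pn$. We place no limit on running time.

\subsection{Simulating Classical Testers}

Goldreich and Ron~\cite{GR16} showed that $q$-query proximity-oblivious testers with
nearly uniform queries can be turned into sample-based testers of cost
$O(n^{1-1/q})$. General testers are harder to handle, because they may rely on a few
coordinates that a sample will miss. Fischer, Lachish, and Vasudev~\cite{FLV15}
overcame this obstacle for non-adaptive testers. Their result applies to adaptive
testers only after an exponential increase in $q$.

Dall'Agnol, Gur, and Lachish~\cite{DGL23} treated adaptive testers directly. Over a
fixed alphabet they obtained cost $n^{1-1/O(q^2\log^2q)}$. They showed that cost
$n^{1-O(1/q)}$ is sometimes necessary, and they left the optimal exponent open. Our
first theorem shows that their lower bound has the right form.

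\begin{theorem}\label{thm:classical}
If $\Pi\subseteq\Sigma^n$ has an $\epsilon$-tester that makes $q$ queries, then it
has a sample-based $2\epsilon$-tester with rate
$O\big(q^5\ln(n|\Sigma|)\cdot(\epsilon n)^{-1/(3q)}\big)$.
\end{theorem}

The precise formulation in Section~\ref{sec:classical-proof} is more general in two
ways. First, it allows any gap $\gamma$ between the two acceptance probabilities,
and the exponent $1/(3q)$ then becomes $1/\lceil q/\gamma\rceil$.
Theorem~\ref{thm:lower} below shows that the order $\gamma/q$ is optimal in both
parameters.

Second, it allows the tester to read an untrusted proof of $\ell$ bits, as in the
proofs of proximity of Gur and Rothblum~\cite{GR18}. For fixed $q$, $\epsilon$, and
$\Sigma$, the cost is then $O(\ell^{1/(3q)}n^{1-1/(3q)}\log n)$. The corresponding
bound in~\cite{DGL23} is linear in $\ell$, so it is sublinear only for short proofs.
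Ours is sublinear for every $\ell\le n^{1-\Omega(1)}$. In particular, if
$2\epsilon$-testing a property takes $\Omega(n)$ samples, then every $q$-query proof
of $\epsilon$-proximity for it has length $\Omega(n/\log^{3q}n)$.

The same formulation applies to codes. A map $\Enc:\{0,1\}^k\to\{0,1\}^n$ is a
\emph{$q$-query relaxed locally decodable code} (RLDC) with radius $\epsilon$ if it
has a decoder of the following kind. Given $i\in[k]$, the decoder makes $q$ queries
to a word $w$ and outputs $0$, $1$, or $\bot$. If $w=\Enc(u)$, it outputs $u_i$ with
probability at least $2/3$. If $w$ is within distance $\epsilon n$ of $\Enc(u)$, it
outputs $1-u_i$ with probability at most $1/3$.

These codes were introduced by Ben-Sasson, Goldreich, Harsha, Sudan, and
Vadhan~\cite{BGHSV06}, and they exist with length $k^{1+O(1/q)}$~\cite{AS21}. Gur
and Lachish~\cite{GL21} proved the first superlinear lower bound, and
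\cite{DGL23} improved it to $k^{1+1/O(q^2\log^2q)}$ for general decoders. Goldberg,
Gur, and Saraogi~\cite{GGS25} recently proved the bound $k^{1+\Omega(1/q)}$ for
\emph{linear} codes, whose decoders can be taken to be non-adaptive and to have
perfect completeness~\cite{Gol24}. We obtain it for all codes and all decoders.

\begin{corollary}\label{cor:rldc}
For fixed $q$ and $\epsilon$, every $q$-query RLDC with radius $\epsilon$ has length
$n=\Omega\big((k/\log k)^{1+1/(3q-1)}\big)$.
\end{corollary}

\subsection{Simulating Quantum Testers}

A quantum algorithm with $q$ queries can be simulated with $n^{1-1/(2q)}$ classical
queries, up to factors depending on $q$, as shown by Bravyi, Gosset, Grier, and
Schaeffer~\cite{BGGS21} following Aaronson and Ambainis~\cite{AA18}. That simulation
chooses which coordinates to read. The sample-based simulations above do not apply
either, since they work with the sets of coordinates read by individual runs. To our
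knowledge, the next theorem is the first sample-based simulation of general quantum
testers.

\begin{theorem}\label{thm:quantum}
There is an absolute constant $c>0$ such that, if $\Pi\subseteq\Sigma^n$ has a
quantum $\epsilon$-tester that makes $q$ queries, then it has a classical
sample-based $2\epsilon$-tester with rate
$O\big(q^4\ln(n|\Sigma|)\cdot(\epsilon n)^{-c/q^4}\big)$.
\end{theorem}

As a consequence, an RLDC with a $q$-query quantum decoder has length
$k^{1+\Omega(1/q^4)}$ for fixed $q$ and $\epsilon$ and large $k$. We do not know the
optimal exponent in Theorem~\ref{thm:quantum}, but it differs from the classical
one.

\begin{theorem}\label{thm:lower}
There are absolute constants $\epsilon,q_1,c_1>0$ for which each of the following
holds for every $q\ge q_1$.
\begin{enumerate}
\item For every $0<\gamma\le2/3$ and infinitely many $n$, some
$\Pi\subseteq\{0,1\}^n$ has a $q$-query algorithm that always accepts its members
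and rejects $\epsilon$-far strings with probability at least $\gamma$, while every
sample-based $2\epsilon$-tester for $\Pi$ has cost at least $n^{1-c_1\gamma/q}$.
\item For infinitely many $n$, some $\Pi\subseteq\{0,1\}^n$ has a $q$-query quantum
$\epsilon$-tester, while every sample-based $2\epsilon$-tester for $\Pi$ has cost at
least $n^{1-c_1/q^2}$.
\end{enumerate}
\end{theorem}

\subsection{Proof Overview and the Container Method}\label{sec:overview}

Blais and Seth~\cite{BS23} analyzed testers for cliques and colorability with a
graded form of the container method of Kleitman and Winston~\cite{KW82}. A greedy
maximum-degree rule gives each independent set a nested sequence of
\emph{fingerprints}, and each fingerprint leaves a \emph{container} whose maximum
degree falls as the fingerprint grows. They do not fix the fingerprint size in
advance. Each independent set gets its own size, at which the container is good
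enough to pay for a union bound over all fingerprints of that size. Later
applications of this idea~\cite{BS24,Set25,GNS26,CSY26} concern dense graphs,
hypergraphs, and relational structures.

We apply the idea to an arbitrary algorithm $A$, with an accepted input $x$ in the
role of the independent set. The \emph{degree} $\deg_x(i)$ of a coordinate is the
probability that $A$ queries it on input $x$. (For quantum algorithms it is the
total query magnitude; see Section~\ref{sec:containers}.) We \emph{rank} the
coordinates by decreasing degree. The fingerprint $F_m(x)$ records the first $m$
coordinates together with their values in $x$, and the container $C_m(x)$ consists
of the remaining coordinates.

Our tester tries every possible fingerprint. It writes the fingerprint over its
input and uses the sample to look for evidence that $A$ accepts the result. A string
that is far from $\Pi$ remains far when a few coordinates are overwritten, so false
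evidence can come only from sampling error. To survive the union bound, this error
must have probability exponentially small in $m$. The evidence we demand therefore
gets stronger as $m$ grows, and we must show that $x$ can supply it for some $m$.

The degrees in $C_m(x)$ are at most $q/m$, which is not small enough. The first
container lemma finds a size at which most runs meet the container only in
coordinates of much smaller degree.

\begin{lemma}[Container Lemma I]\label{lem:CL1}
Let $A$ be a classical $q$-query algorithm and let $x\in\Sigma^n$. Let $\ell,b\ge1$
and $\Lambda\ge2$ be integers with $\ell\Lambda^b\le n$. Then there is an
$m\in\{\ell,\ell\Lambda,\dots,\ell\Lambda^b\}$ such that the following holds with
probability at least $1-q/(b+1)$. The distinct coordinates $i_1,i_2,\dots$ of
$C_m(x)$ that $A$ queries on input $x$, listed by increasing rank, satisfy
\begin{equation}\label{eq:spread}
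\deg_x(i_t)\le\frac{q}{m\Lambda^t}\qquad\text{for every }t.
\end{equation}
\end{lemma}

As evidence, the tester asks for an estimate of the acceptance probability that
stays large however we delete a set of sampled coordinates somewhat larger than the
fingerprint. False evidence of this kind is exponentially unlikely, with no
assumption on how $A$ behaves on far inputs. So we need structure only on the
accepted input, and this is why adaptivity and large alphabets cause no difficulty.

For quantum algorithms we cannot discard individual runs, and we use a different
guarantee.

\begin{lemma}[Container Lemma II]\label{lem:CL2}
Let $A$ be a quantum $q$-query algorithm and let $x\in\Sigma^n$. Let $\ell,b\ge1$
and $\Lambda\ge2$ be integers with $\ell\Lambda^b\le n$. Then there is an
$m\in\{\ell,\ell\Lambda,\dots,\ell\Lambda^{b-1}\}$ such that changing $x$ in at most
$(\Lambda-1)m$ coordinates of $C_m(x)$ changes the acceptance probability of $A$ by
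at most $2q/\sqrt b$.
\end{lemma}

We combine it with an estimator for the acceptance probability that is allowed to
erase that many coordinates of the input.

Several other ingredients come from earlier work. Guessing the values on a set of
heavy coordinates is the method of~\cite{FLV15,GL21,DGL23}, where that set is the
kernel of a sunflower-like family. The closest precursor of Lemma~\ref{lem:CL1} is
the extraction of a spread family from a query distribution in~\cite{GGS25}. The
deletion argument is due to R\"odl and Ruci\'nski~\cite{RR95}; see also~\cite{JR04}.
Lemma~\ref{lem:CL2} uses the hybrid argument of~\cite{BBBV97}, and our quantum
estimator sparsifies the state after each query, as does~\cite{BGGS21}.
Theorem~\ref{thm:lower} uses the nested code of~\cite{BGHSV06}.

\subsection{Discussion}

Three questions remain.

\paragraph{The leading constant.}
The optimal classical exponent has order $\gamma/q$, but the constant $c_1$ in
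Theorem~\ref{thm:lower} depends on a construction of PCPs of proximity. Is the
exponent $(1+o(1))\gamma/q$ as $q$ grows?

\paragraph{The quantum exponent.}
Our bounds place it between $\Omega(1/q^4)$ and $O(1/q^2)$. One factor of $q^2$ in
Theorem~\ref{thm:quantum} comes from Lemma~\ref{lem:CL2} and reflects Grover search.
The other comes from the estimator, and we do not know whether it is needed.

\paragraph{Time complexity.}
Both testers enumerate fingerprints and may take exponential time. It would be
useful to know for which testers a good fingerprint can be found efficiently from
the sample.

\section{The Container Method}\label{sec:containers}

This section fixes the models, defines fingerprints and containers, and records the
facts that both simulations use.

\subsection{Robust Verifiers}

The following definition is a form of the robust local algorithms of~\cite{DGL23}.
Let $\cY,\cN\subseteq\Sigma^n$, let $0<\epsilon,\gamma\le1$, and let $q,\ell\ge1$ be
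integers. An \emph{$\epsilon$-robust verifier} for $(\cY,\cN)$ with $q$ queries, gap
$\gamma$, and proof length $\ell$ is a family of $q$-query algorithms $A_\pi$,
indexed by $\pi\in\{0,1\}^\ell$, with a threshold $s\in[0,1-\gamma]$ such that
\begin{itemize}
\item every $x\in\cY$ is accepted by some $A_\pi$ with probability at least
$s+\gamma$, and
\item every string within distance $\epsilon n$ of $\cN$ is accepted by every
$A_\pi$ with probability at most $s$.
\end{itemize}
An algorithm \emph{separates} $\cY$ from $\cN$ if it accepts members of $\cY$ with
probability at least $2/3$ and members of $\cN$ with probability at most $1/3$.

An $\epsilon$-tester for $\Pi$ is such a verifier with $\gamma=1/3$ and $\ell=1$; it
ignores the proof. Here $\cY=\Pi$, and $\cN$ is the set of strings that are
$2\epsilon$-far from $\Pi$. The same holds, with larger $\ell$, for a proof of
proximity.

A quantum algorithm acts on a space $\cH=\bigoplus_{i\in[n]}\cH_i$, and we write
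$P_i$ for the projection onto $\cH_i$. A query applies $O_x=\bigoplus_iO_i(x_i)$,
where each $O_i(\sigma)$ is a unitary on $\cH_i$. The standard oracle has this form.
The algorithm applies $U_0,O_x,U_1,\dots,O_x,U_q$ to a unit vector $e$, for fixed
unitaries $U_t$, and then measures a fixed projection. If $\psi_t$ is its state just
before the $t$-th query on input $x$, we set
$\deg_x(i)=\sum_{t=1}^q\|P_i\psi_t\|^2$.

\subsection{Fingerprint and Container Procedure}

A \emph{fingerprint} of size $m$ is a map $F:K\to\Sigma$ with $K\subseteq[n]$ and
$|K|=m$. For $y\in\Sigma^n$, we write $y^F$ for the string that agrees with $F$ on
$K$ and with $y$ elsewhere. Algorithm~\ref{alg} produces the fingerprints and
containers of an input $x$. The coordinate $v_m$ that it selects in round $m$ has
\emph{rank} $m$.

\begin{algorithm}[ht]
\caption{Fingerprints and containers of an input}\label{alg}
\KwIn{A query algorithm $A$ and a string $x\in\Sigma^n$}
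$C_0\gets[n]$\;
\For{$m=1,\dots,n$}{
 $v_m\gets$ the coordinate of $C_{m-1}$ with largest $\deg_x$, ties broken by index\;
 $F_m\gets$ the restriction of $x$ to $\{v_1,\dots,v_m\}$\;
 $C_m\gets C_{m-1}\setminus\{v_m\}$\;
}
\end{algorithm}

The tester never runs this procedure, which is used only in the analysis. Note that
$x^{F_m(x)}=x$ for every $m$.

\subsection{Basic Properties}

The first property is the analogue of the maximum degree bound for containers
in~\cite{BS23}.

\begin{proposition}\label{prop:degree}
For a classical or quantum $q$-query algorithm, $\sum_i\deg_x(i)\le q$, and the
coordinate of rank $j$ has degree at most $q/j$.
\end{proposition}

\begin{proof}
Each query contributes at most $1$ to the sum. The first $j$ coordinates all have
degree at least that of the $j$-th.
\end{proof}

The second is the union bound, taken one size at a time. From now on, let
$\lambda=\ln(2n|\Sigma|)$.

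\begin{proposition}\label{prop:union}
Consider a collection of events, at most one for each pair $(\pi,F)$ of a proof
$\pi\in\{0,1\}^\ell$ and a fingerprint $F$ with $|F|\ge\ell$. If the event for
$(\pi,F)$ has probability at most $e^{-2\lambda|F|}$, then the union of the events
has probability at most $1/3$.
\end{proposition}

\begin{proof}
For $m\ge\ell$ there are at most $2^\ell(n|\Sigma|)^m\le e^{\lambda m}$ pairs with
$|F|=m$. Since $e^\lambda\ge4$, the probabilities sum to at most
$\sum_{m\ge1}4^{-m}=1/3$.
\end{proof}

\section{Simulating Classical Testers}

We first define the evidence that the tester looks for. We then prove
Lemma~\ref{lem:CL1} and combine the two.

\subsection{Deletion Lemma}

Fix $p\in(0,1]$. Let $\nu$ assign nonnegative weights to the subsets of $[n]$ of
size at most $q$, including the empty set, and let $|\nu|$ be its total weight. For
$T\subseteq[n]$ and an integer $h\ge1$, define
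\[
X_\nu(T)=\sum_{B\subseteq T}\nu(B)\,p^{-|B|}
\qquad\text{and}\qquad
\score_{\nu,h}(T)=\min_{|R|\le qh}X_\nu(T\setminus R).
\]
For a $p$-sample $S$ we have $\E[X_\nu(S)]=|\nu|$. The score is monotone in $\nu$.
We measure the overlap between the sets by
\[
\Delta(\nu)=\sum_{B,B'}\nu(B)\,\nu(B')\,|B\cap B'|\,p^{-|B\cap B'|}.
\]

\begin{lemma}[Deletion Lemma]\label{lem:deletion}
Let $S$ be a $p$-sample.
\begin{enumerate}
\item For every $\tau>0$, we have $\Pr[\score_{\nu,h}(S)\ge\tau]\le(|\nu|/\tau)^h$.
\item With probability at least $2/3$, we have
$\score_{\nu,h}(S)\ge|\nu|-2\sqrt{6qh\,\Delta(\nu)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, let $Z$ be the sum of $\prod_{j=1}^h\nu(B_j)p^{-|B_j|}$ over all
sequences $(B_1,\dots,B_h)$ of pairwise disjoint subsets of $S$. Disjoint sets lie
in $S$ independently, so $\E[Z]\le|\nu|^h$. Suppose that the score is at least
$\tau$. Whatever $B_1,\dots,B_{j-1}$ are, their union $R$ has size at most $qh$, so
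the sum of $\nu(B_j)p^{-|B_j|}$ over the choices of $B_j$ is
$X_\nu(S\setminus R)\ge\tau$. Hence $Z\ge\tau^h$, and Markov's inequality gives the
bound.

For the second part, write $\Delta=\Delta(\nu)$ and let
$D_i=\sum_{B:\,i\in B\subseteq S}\nu(B)p^{-|B|}$. Since
$\Pr[B\cup B'\subseteq S]=p^{|B|+|B'|-|B\cap B'|}$, we have
\[
\operatorname{Var}[X_\nu(S)]=\sum_{B,B'}\nu(B)\nu(B')\big(p^{-|B\cap B'|}-1\big)\le\Delta
\qquad\text{and}\qquad
\E\Big[\sum_iD_i^2\Big]=\Delta .
\]
By the inequalities of Chebyshev and Markov, with probability at least $2/3$ both
$X_\nu(S)\ge|\nu|-\sqrt{6\Delta}$ and $\sum_iD_i^2\le6\Delta$ hold. In that case,
by Cauchy--Schwarz, deleting a set $R$ with $|R|\le qh$ lowers $X_\nu$ by at most
$\sum_{i\in R}D_i\le\sqrt{6qh\Delta}$.
\end{proof}

\subsection{Proof of Container Lemma I}

\begin{proof}[Proof of Lemma~\ref{lem:CL1}]
Put $m_a=\ell\Lambda^a$ for all integers $a\ge0$. Fix a run of $A$ on $x$, and let
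$Q$ be the set of coordinates it queries. Call $a$ \emph{bad} for this run if, for
some $t\ge1$, at least $t$ elements of $Q$ have rank in the interval
$(m_a,m_{a+t}]$.

We claim that at most $q$ values are bad. Let $a_1$ be the smallest bad value, and
let $t_1$ witness that it is bad. Given $a_j$ and $t_j$, let $a_{j+1}$ be the
smallest bad value that is at least $a_j+t_j$, if there is one, and let $t_{j+1}$ be
a witness for it. The intervals $(m_{a_j},m_{a_j+t_j}]$ are disjoint, and the $j$-th
contains the ranks of at least $t_j$ elements of $Q$. So the process ends, and
$\sum_jt_j\le q$. Every bad value lies in one of the sets
$\{a_j,\dots,a_j+t_j-1\}$, which proves the claim.

By averaging, some $a\in\{0,\dots,b\}$ is bad with probability at most $q/(b+1)$.
Take $m=m_a$. In a run for which $a$ is not bad, the $t$-th element of $Q\cap C_m(x)$
has rank greater than $m_{a+t}=m\Lambda^t$. Proposition~\ref{prop:degree} then
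gives~\eqref{eq:spread}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classical}}\label{sec:classical-proof}

\begin{thmone}[Precise formulation]
Suppose that $(\cY,\cN)$ has a classical $\epsilon$-robust verifier with $q$
queries, gap $\gamma$, and proof length $\ell$. Then $\cY$ is separated from $\cN$
by a sample-based algorithm with rate
\[
O\left(\frac{q^5}{\gamma^6}\,\ln(n|\Sigma|)
\left(\frac{\ell}{\epsilon n}\right)^{1/\lceil q/\gamma\rceil}\right).
\]
\end{thmone}

\begin{proof}
If $\epsilon n<\ell$, the bound allows us to read the whole input. Otherwise set
\[
b=\lceil q/\gamma\rceil,\qquad
\eta=\frac{\gamma}{b+1},\qquad
\Lambda=\big\lfloor(\epsilon n/\ell)^{1/b}\big\rfloor,\qquad
p=\frac{2000\,q^2\lambda}{\eta^3\Lambda}.
\]
Since $\eta\ge\gamma^2/(3q)$, the value $p$ satisfies the stated bound. If $p\ge1$
we again read the whole input, so assume that $p<1$. Then $\Lambda\ge p\Lambda\ge2$.
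Let $\tau=s+\eta/2$ and $h_m=\lceil4\lambda m/\eta\rceil\le5\lambda m/\eta$.

\paragraph{The algorithm.}
Let $y$ be the input. For a proof $\pi$ and a fingerprint $F$ with domain $K$, let
$\nu_{\pi,F}(B)$ be the probability that $A_\pi$ accepts $y^F$ and that the set of
coordinates it queries outside $K$ is exactly $B$. This number is determined by
$\pi$, $F$, and the values of $y$ on $B$, even when $A_\pi$ is adaptive. Indeed, for
each outcome of the coins we can follow the run until it halts or leaves $K\cup B$.
Therefore the score of $\nu_{\pi,F}$ on $S$ can be computed from the values of $y$
on $S$.

The algorithm draws a $p$-sample $S$. It accepts if there are a proof $\pi$ and a
fingerprint $F$ of some size $m\in\{\ell,\ell\Lambda,\dots,\ell\Lambda^b\}$ such
that
\[
\score_{\nu_{\pi,F},\,h_m}(S)\ge\tau .
\]

\paragraph{Soundness.}
Let $y\in\cN$, and fix $\pi$ and $F$. Since $m\le\ell\Lambda^b\le\epsilon n$, the
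string $y^F$ is within distance $\epsilon n$ of $\cN$, and so $|\nu_{\pi,F}|\le s$.
As $\tau\le1$, we have $s/\tau\le1-\eta/2$. By the first part of
Lemma~\ref{lem:deletion}, the pair $(\pi,F)$ causes acceptance with probability at
most $e^{-\eta h_m/2}\le e^{-2\lambda m}$. By Proposition~\ref{prop:union}, the
algorithm accepts with probability at most $1/3$.

\paragraph{Completeness.}
Let the input be $x\in\cY$, and let $A_\pi$ accept it with probability at least
$s+\gamma$. Take $m$ from Lemma~\ref{lem:CL1} applied to $A_\pi$, and let
$F=F_m(x)$, so that $x^F=x$. Let $\nu\le\nu_{\pi,F}$ be obtained by keeping only the
sets $B$ that satisfy~\eqref{eq:spread}. Since $q\le\gamma b$,
\[
|\nu|\ge s+\gamma-\frac{q}{b+1}\ge s+\eta .
\]

We now bound $\Delta(\nu)$. Fix a set $B=\{i_1,i_2,\dots\}$ in the support of $\nu$,
listed by increasing rank. If $B'$ meets $B$ and $t$ is the largest index with
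$i_t\in B'$, then $|B\cap B'|\le t$. The sets $B'$ that contain $i_t$ have total
weight at most $\deg_x(i_t)\le q/(m\Lambda^t)$. Using $|\nu|\le1$ and
$p\Lambda\ge2$, we get
\[
\Delta(\nu)\le\sum_{t\ge1}t\,p^{-t}\frac{q}{m\Lambda^t}\le\frac{4q}{m\,p\Lambda}.
\]
The size $m$ of the fingerprint now cancels:
\[
6qh_m\Delta(\nu)\le\frac{120\,q^2\lambda}{\eta\,p\Lambda}\le\frac{\eta^2}{16}.
\]
By the second part of Lemma~\ref{lem:deletion}, with probability at least $2/3$ the
score of $\nu$ is at least $s+\eta-\eta/2=\tau$. The score of $\nu_{\pi,F}$ is no
smaller, so the algorithm accepts.
\end{proof}

\begin{remark}
The tester never needs to know which runs satisfy~\eqref{eq:spread}. The other runs
can only raise the score on $x$, and the soundness bound holds for every weighting.
\end{remark}

\section{Simulating Quantum Testers}

We prove Lemma~\ref{lem:CL2}, construct the estimator, and then deduce
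Theorem~\ref{thm:quantum}.

\subsection{Proof of Container Lemma II}

\begin{proof}[Proof of Lemma~\ref{lem:CL2}]
The $b$ rank intervals $(\ell\Lambda^a,\ell\Lambda^{a+1}]$ with $0\le a<b$ are
disjoint. By Proposition~\ref{prop:degree}, the coordinates in one of them have
total degree at most $q/b$. Let $m$ be the left endpoint of that interval. These are
the $(\Lambda-1)m$ coordinates of largest degree in $C_m(x)$. Hence every
$D\subseteq C_m(x)$ with $|D|\le(\Lambda-1)m$ has total degree at most $q/b$.

Let $x'$ agree with $x$ outside such a set $D$. Replacing the queries one at a time
shows that the distance between the final states on $x$ and $x'$ is at most
\[
\sum_{t=1}^q\|(O_x-O_{x'})\psi_t\|
\le2\sum_{t=1}^q\Big(\sum_{i\in D}\|P_i\psi_t\|^2\Big)^{1/2}
\le2\Big(q\sum_{i\in D}\deg_x(i)\Big)^{1/2}\le\frac{2q}{\sqrt b}.
\]
The acceptance probabilities differ by at most the trace distance of the final
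states, which is at most their Euclidean distance.
\end{proof}

\subsection{Erasure Lemma}

Let $d=2q$. Expanding the squared norm in the final measurement, we can write the
acceptance probability of a $q$-query quantum algorithm on input $z$ as
\begin{equation}\label{eq:form}
f(z)=\big\langle e,\;W_d\,O^{d}_z\,W_{d-1}\cdots W_1\,O^{1}_z\,W_0\,e\big\rangle .
\end{equation}
Here the $W_t$ are fixed operators of norm at most $1$, and each
$O^t_z=\bigoplus_iO^t_i(z_i)$ is $O_z$ or its adjoint. Fix a symbol $0\in\Sigma$.
For $H\subseteq[n]$, let $z[H]$ be the string obtained from $z$ by setting the
coordinates in $H$ to $0$.

\begin{lemma}[Erasure Lemma]\label{lem:erasure}
Let $f$ be as in~\eqref{eq:form}, let $p\in(0,1]$ and $r\ge1$, and put
$\Gamma=5000\,d^3\lambda\,p^{-2d-2}$. There is a procedure that reads $z$ on $d$
independent $p$-samples and outputs a number $\hat f$ and a set $H$ with
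$|H|\le r\Gamma^{d+1}$ such that, for every $z$,
\[
\Pr\big[\,|\hat f-f(z[H])|>1/12\,\big]\le e^{-r}.
\]
\end{lemma}

\begin{proof}
Let $S_1,\dots,S_d$ be the samples. For $0\le t\le d$, put $N_t=r\Gamma^{d+1-t}$ and
$M_t=2p^{-2d}N_t/\Gamma$. The procedure follows the product in~\eqref{eq:form}. At
each step it erases the heavy coordinates and samples the others. Start with
$w_1=W_0e$ and $H_0=\emptyset$, and for $t=1,\dots,d$ set
\begin{align*}
H_t&=H_{t-1}\cup\{i:\|P_iw_t\|^2>1/N_t\},\\
\widetilde O^t&=\sum_{i\in H_t}O_i^t(0)P_i+\frac1p\sum_{i\in S_t\setminus H_t}O^t_i(z_i)P_i,\\
w_{t+1}&=W_t\widetilde O^tw_t .
\end{align*}
The output is $\hat f=\operatorname{Re}\langle e,w_{d+1}\rangle$ and $H=H_d$.

The operator $\widetilde O^t$ is block diagonal with norm at most $1/p$, so
$\|w_t\|\le p^{-d}$ for all $t$. Thus $|H_t\setminus H_{t-1}|\le p^{-2d}N_t$.
Summing a geometric series gives
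\begin{equation}\label{eq:later}
|H\setminus H_t|\le M_t\qquad\text{for }0\le t\le d .
\end{equation}
In particular, $|H|\le M_0\le r\Gamma^{d+1}$.

For $J\subseteq[n]$, let
$\phi_t^J=\big(W_dO^d_{z[J]}\cdots W_{t+1}O^{t+1}_{z[J]}W_t\big)^*e$, with
$\phi_d^J=W_d^*e$. This vector has norm at most $1$. By telescoping,
\[
\hat f-f(z[H])=\sum_{t=1}^d
\operatorname{Re}\big\langle\phi_t^H,(\widetilde O^t-O^t_{z[H_t]})w_t\big\rangle
+\sum_{t=1}^d
\operatorname{Re}\big\langle\phi_t^H,(O^t_{z[H_t]}-O^t_{z[H]})w_t\big\rangle .
\]
It suffices to bound each of these $2d$ terms in absolute value by $\alpha=1/(24d)$.

In the second sum, the two oracles differ only on the blocks in $H\setminus H_t$,
and $\|P_iw_t\|^2\le1/N_t$ on each of those blocks. By~\eqref{eq:later}, the $t$-th
term has absolute value at most
$2\sqrt{M_t/N_t}=2\sqrt{2p^{-2d}/\Gamma}\le\alpha$.

For the $t$-th term of the first sum, condition on $S_1,\dots,S_{t-1}$. This fixes
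$w_t$ and $H_t$. The set $H$ still depends on $S_t$, so we first replace it by a
fixed set $J\supseteq H_t$ with $|J\setminus H_t|\le M_t$. The term becomes
\[
\sum_{i\notin H_t}\Big(\frac{\mathbf 1[i\in S_t]}{p}-1\Big)a_i,
\qquad\text{where }
a_i=\operatorname{Re}\big\langle P_i\phi_t^J,\;O_i^t(z_i)P_iw_t\big\rangle .
\]
The summands are independent with mean zero, and
$\sum_{i\notin H_t}a_i^2\le\sum_i\|P_i\phi_t^J\|^2/N_t\le1/N_t$. By Hoeffding's
inequality, the sum exceeds $\alpha$ in absolute value with probability at most
\[
2\exp(-2\alpha^2p^2N_t)=2\exp\Big(-\frac{5000}{576}\,d\lambda M_t\Big)
\le2\exp(-8d\lambda M_t).
\]
There are at most $(n+1)^{M_t}\le e^{\lambda M_t}$ choices of $J$, and
by~\eqref{eq:later} one of them is $H$. Since $M_t\ge2r$, the $t$-th term exceeds
$\alpha$ with probability at most $2e^{-14dr}\le e^{-r}/d$. A union bound over $t$
completes the proof.
\end{proof}

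\subsection{Proof of Theorem~\ref{thm:quantum}}

\begin{thmtwo}[Precise formulation]
Suppose that $(\cY,\cN)$ has a quantum $\epsilon$-robust verifier with $q$ queries,
gap $1/3$, and (classical) proof length $\ell$. Then $\cY$ is separated from $\cN$
by a classical sample-based algorithm with rate
\[
O\left(q^4\ln(n|\Sigma|)
\left(\frac{\ell}{\epsilon n}\right)^{1/(1152\,q^2(2q+1)^2)}\right).
\]
\end{thmtwo}

\begin{proof}
As before, assume that $\epsilon n\ge\ell$. Set
\[
b=(24q)^2,\qquad\Lambda=\big\lfloor(\epsilon n/\ell)^{1/b}\big\rfloor,\qquad
p=5000\,d^3\lambda\,\Lambda^{-1/(2(d+1)^2)} .
\]
The algorithm uses $d$ independent $p$-samples. It can generate them from a single
sample of rate $dp$, and this rate satisfies the stated bound. We may assume that
$dp<1$, so $\Lambda\ge2$. With $\Gamma$ as in Lemma~\ref{lem:erasure},
\begin{equation}\label{eq:Gamma}
2\lambda\,\Gamma^{d+1}
=2\lambda\,(5000\,d^3\lambda)^{(d+1)-2(d+1)^2}\Lambda\le\Lambda/2\le\Lambda-1 .
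\end{equation}

For a proof $\pi$ and a fingerprint $F$, let $f_{\pi,F}(y)$ be the probability that
$A_\pi$ accepts $y^F$. This function has the form~\eqref{eq:form}, with constant
oracle blocks on the domain of $F$. For every $\pi$ and every $F$ of size
$m\in\{\ell,\ell\Lambda,\dots,\ell\Lambda^{b-1}\}$, the algorithm runs the procedure
of Lemma~\ref{lem:erasure} on $f_{\pi,F}$ with $r=2\lambda m$. All runs use the same
samples. It accepts if some run outputs $\hat f\ge s+1/6$. By~\eqref{eq:Gamma}, each
run erases a set $H$ of at most $(\Lambda-1)m$ coordinates.

Let the input be $y\in\cN$. In every run, the string $(y[H])^F$ differs from $y$ in
at most $\Lambda m\le\epsilon n$ coordinates, so $f_{\pi,F}(y[H])\le s$. The run for
$(\pi,F)$ therefore outputs more than $s+1/12$ with probability at most
$e^{-2\lambda m}$. By Proposition~\ref{prop:union}, the algorithm accepts with
probability at most $1/3$.

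Now let the input be $x\in\cY$, and let $A_\pi$ accept it with probability at least
$s+1/3$. Take $m$ from Lemma~\ref{lem:CL2} and $F=F_m(x)$. The string $(x[H])^F$
differs from $x$ only on $H\cap C_m(x)$. Whatever $H$ is, Lemma~\ref{lem:CL2} gives
$f_{\pi,F}(x[H])\ge s+1/3-1/12$. So this run outputs $\hat f\ge s+1/6$ with
probability at least $1-e^{-2\lambda m}\ge2/3$.
\end{proof}

\section{Codes and Lower Bounds}

Both results in this section use the following form of an argument of Katz and
Trevisan~\cite{KT00}.

\begin{lemma}\label{lem:info}
Let $\Enc:\{0,1\}^k\to\{0,1\}^n$. Suppose that, for every $i\in[k]$, a sample-based
algorithm with rate $p$ separates $\{\Enc(u):u_i=0\}$ from $\{\Enc(u):u_i=1\}$. Then
$k\le13\,pn$.
\end{lemma}

\begin{proof}
Let $u$ be uniform and let $S$ be an independent $p$-sample. The view consisting of
$S$ and the values of $\Enc(u)$ on $S$ has at most $\E|S|=pn$ bits of mutual
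information with $u$. By Fano's inequality it has at least $1-\mathrm H_2(1/3)>1/13$
bits with each $u_i$. As the bits $u_i$ are independent, these amounts add up to at
most $pn$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:rldc}}

\begin{proof}
Fix $i$, and let $\cY=\{\Enc(u):u_i=0\}$ and $\cN=\{\Enc(u):u_i=1\}$. The algorithm
that runs the decoder on $i$ and accepts when the output is $0$ is an
$\epsilon$-robust verifier with gap $1/3$. By Theorem~\ref{thm:classical} and
Lemma~\ref{lem:info}, we have $k=O(n^{1-1/(3q)}\log n)$. If $n\ge k^2$ there is
nothing to prove. Otherwise $\log n\le2\log k$, and the bound follows by
rearranging.
\end{proof}

The bound for quantum decoders follows in the same way from
Theorem~\ref{thm:quantum}.

\subsection{Proof of Theorem~\ref{thm:lower}}

We use two published constructions.

\begin{itemize}
\item \emph{Good codes}~\cite{Spi96}. There are a constant $\delta>0$ and an integer
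$c_0$ such that, for every $j\ge1$, some code $E:\{0,1\}^j\to\{0,1\}^{c_0j}$ has
relative distance at least $\delta$ and an encoding circuit of size $O(j)$. After
adjusting the constants, we may assume that each codeword begins with its message.
\item \emph{PCPs of proximity}~\cite{BSS08,Din07}. For every fixed $\delta'>0$,
every Boolean circuit of size $T$ has a verifier that makes $O(1)$ queries to an
input and to a proof of length $T\log^{O(1)}T$. Each satisfying input has a proof
that is always accepted. An input that is $\delta'$-far from all satisfying inputs
is rejected with probability at least $1/2$, whatever the proof.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\epsilon=\delta/4$ and $\delta'=\epsilon/8$. Fix $L\ge1$, let $D$ be a large
integer, and put $k=D^L$. Split $[k]$ recursively into $D$ equal blocks. This gives
a tree of depth $L$ whose root is $[k]$ and whose leaves are single indices.

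The word $\Enc(u)$ has an auxiliary part and a main part. The auxiliary part
contains $w_I=E(u|_I)$ for every block $I$. For every block $I$ with parent $I'$, it
also contains a PCP of proximity for the following statement: the string formed by
$w_{I'}$ and $D$ copies of $w_I$ consists of the encoding of some
$\xi\in\{0,1\}^{I'}$ and $D$ copies of the encoding of $\xi|_I$. A circuit of size
$O(|I'|)$ checks this statement, so the auxiliary part has length at most
$D^{L+1}\log^{O(1)}D$. The main part consists of copies of $E(u)$. We use just
enough copies to make the auxiliary part at most an $\epsilon/4$ fraction of the
total length $n$. Thus $D^{L+1}\le n\le D^{L+1}\log^{O(1)}D$.

Let $\Pi_i=\{\Enc(u):u_i=0\}$. If $u_i=1$, then $\Enc(u)$ has distance at least
$\delta(1-\epsilon/4)n\ge2\epsilon n$ from $\Pi_i$. By Lemma~\ref{lem:info}, there
is an $i$ for which every sample-based $2\epsilon$-tester for $\Pi_i$ has cost at
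least $k/13$. For large $D$, this is at least $n^{1-2/(L+1)}$.

Now consider the following $L+2$ checks on an arbitrary string. One check reads the
word of the leaf $i$ and compares it with $E(0)$. The next $L$ checks run the PCP
verifiers along the path from this leaf to the root. The last check compares
$\lceil4/\epsilon\rceil$ random positions of the main part with the corresponding
positions of the root word. Each check makes at most $q_0$ queries, for an absolute
constant $q_0$, and members of $\Pi_i$ always pass.

Suppose that every check rejects with probability less than $1/2$. Then each two
consecutive words on the path are both within relative distance $\epsilon/4$ of a
consistent pair of codewords. Since $\epsilon/4<\delta/2$, these codewords are
unique. So the root word is within relative distance $\epsilon/4$ of $E(u)$ for some
$u$ with $u_i=0$. The main part is within relative distance $\epsilon/4$ of copies
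of the root word. Counting the auxiliary part as well, the string is within distance
$3\epsilon n/4$ of $\Enc(u)\in\Pi_i$. It follows that a uniformly random check
rejects every $\epsilon$-far string with probability at least $1/(2L+4)$.

For the first statement, let $g=\lfloor q/q_0\rfloor$ and
$L=\lfloor g/(4\gamma)\rfloor-2$. When $q\ge8q_0$ we have $L\ge1$ and
$L+1=\Omega(q/\gamma)$. Running $g$ independent random checks rejects every
$\epsilon$-far string with probability at least $1-e^{-2\gamma}\ge\gamma$.

For the second statement, amplitude amplification~\cite{BHMT02} distinguishes
rejection probability $0$ from rejection probability at least $1/(2L+4)$, with error
at most $1/3$, using $O(q_0\sqrt L)$ quantum queries. So we may take
$L=\Theta(q^2)$.
\end{proof}

\end{document}
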